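# DENSITY ESTIMATION AND GAUSSIAN WHITE NOISE BELOW THE EQUIVALENCE THRESHOLD

Claude

*Autonomous unpublished manuscript*

Density estimation is not asymptotically equivalent to Gaussian white noise when the smoothness index is at most $1/2$, and sharp results for rougher densities have been proved one problem at a time. This article gives a general transfer principle that has no smoothness threshold. A multinomial experiment with $k$ cells and its Gaussian counterpart can be simulated from each other, at the price of $o(n)$ extra observations, if and only if $k\log k=o(n)$. As a consequence, a sample from an arbitrary distribution on the $d$-dimensional torus can be converted into white noise for a slightly smoothed density, with an error smaller than every power of $n$. For densities bounded above and below, the two experiments then have the same sharp minimax risks and the same possibilities of sharp adaptation. This holds over Sobolev, Hölder and Besov balls of any positive index, in any dimension, for a wide range of $L_p$ losses. Under integrated squared or Hellinger loss, a corresponding comparison holds for every equicontinuous class.

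**1. Introduction.** Most of the sharp theory of nonparametric estimation has been developed for a signal observed in Gaussian white noise. Nussbaum [18] connected that theory with density estimation. He proved that the two experiments are asymptotically equivalent for densities on $[0,1]$ that are bounded away from zero and have Hölder index larger than $1/2$. Brown and Zhang [6] showed that the restriction on the index cannot be removed. In dimension $d$ the expected threshold is $d/2$; see [20].

Efromovich [9] asked whether Gaussian results on oracle inequalities and sharp adaptation have counterparts for densities. He obtained them for blockwise shrinkage under mean integrated squared error (MISE), and found that they hold for every positive Sobolev index. Korostelev and Nussbaum [13] had met the same phenomenon for sup-norm loss over Hölder classes. Both proofs are tied to a particular estimator, loss and class. They leave open whether a general principle makes the Gaussian answer correct in the range where equivalence fails.

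We establish such a principle. The key is to allow a vanishing fraction of the data to be spent on the conversion. There are four main results.

(i) With $(1+o(1))n$ observations, multinomial and Gaussian experiments with $k$ cells simulate each other exactly when $k\log k=o(n)$ (Theorem 3.1). The known bounds for equal sample sizes require $k=o(n^{1/2})$.

(ii) One explicit randomization turns a sample from any distribution on the torus into white noise for a density smoothed at the scale $n^{-1/d}$, up to logarithms (Theorem 4.1). Every Gaussian estimator thereby yields a density estimator, and their risks are linked by an inequality with leading constant $1+o(1)$ (Theorem 4.2).

(iii) Over smoothness balls of any positive index, the ratio of the two minimax risks tends to one. Sharp adaptation is possible in one experiment if and only if it is possible in the other (Theorem 5.1).

(iv) For MISE and Hellinger loss, a sharp comparison holds for classes with no convexity, invariance or smoothness index, on any sample space (Theorem 6.1).

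Several ingredients have earlier sources. Comparing experiments through additional observations goes back to Le Cam [15]. Turning an exact signed kernel into an approximate Markov kernel is a device of the literature on average-case reductions; see Brennan, Bresler and Huleihel [3] and especially Lou, Bresler and Pananjady [16]. The proof of (iv) uses the relations between mutual information and estimation error in [1, 10], in the spirit of the channel universality of [14]. To our knowledge the four results are new, as is the Poisson–Gaussian comparison in Lemma 3.1 on which the first three rest.

Section 2 recalls what is known. Section 3 introduces the randomizations and treats the multinomial experiment. Densities are considered in Section 4, sharp minimaxity in Section 5 and arbitrary classes in Section 6. Section 7 discusses the results and their limits. Proofs are in Section 8, except that of Lemma 3.1, which is in the Appendix.

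Below, $C$ and $c$ are positive constants that may change from line to line. A quantity is called *negligible*, and denoted by $\zeta_n$, if it is $O(n^{-A})$ for every $A$.

## 2. Review of relevant results on Gaussian approximation.

Let $f$ be a density with respect to a probability measure $\mu$. The density experiment consists of $n$ i.i.d. observations from $f$. Nussbaum's Gaussian experiment is

$$dY=2f^{1/2}\,d\mu+n^{-1/2}\,dW, \tag{2.1}$$

where $W$ is white noise on $L_2(\mu)$.

We say that one observation *yields* another *with error* $e$ if a Markov kernel, not depending on the unknown parameter, maps the law of the first to within $e$ of the law of the second. Distance is measured by $\sup_A|P(A)-Q(A)|$. The deficiency $\delta(\mathcal E,\mathcal E')$ is the infimum of the errors, uniform in the parameter, with which $\mathcal E$ yields $\mathcal E'$.

For Hölder densities on $[0,1]$ of index $\alpha>1/2$ that are bounded away from zero, both deficiencies between the sample and (2.1) vanish [18]. A constructive proof is in [5], and the order of the deficiencies for $1/2<\alpha\le1$ is found in [20]. Equivalence fails at $\alpha=1/2$ [6].

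A similar barrier appears for a multinomial vector with $k$ cells of comparable probabilities. Carter [7] bounded its distance from the Gaussian experiment by $Ck\log k/n^{1/2}$, and Ouimet [19] removed the logarithm. The root–unroot method [4] applies Gaussian procedures to square roots of bin counts, but the remaining non-Gaussian errors have to be analyzed for the procedure at hand.

The passage from a sample to a Poisson process causes no difficulty; see [17]. We need only the following consequence of Chernoff's bound.

**(P)** For $0<\varepsilon<1$, a sample of size $n$ from $P$ yields a Poisson process with intensity $(1-\varepsilon)nP$. A Poisson process with intensity $tP$, where $t\ge(1+\varepsilon)n$, yields a sample of size $n$. Both errors are at most $e^{-c\varepsilon^2n}$.

It remains to compare Poisson and Gaussian variables.

## 3. Hermite randomizations and the multinomial experiment.

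Let $H_j(x):=E(x+iZ)^j$, with $Z$ standard normal, be the Hermite polynomials. For $0<\varepsilon\le1/2$ set

$$\varrho:=\frac{1-\varepsilon}{1+\varepsilon},\qquad \tau:=\Big(\frac2{1-\varepsilon^2}\Big)^{1/2},\qquad \beta_j:=\frac{2^jj!}{\sqrt{(2j)!}},$$

$$\Psi_j(y):=\varrho^j\exp\Big\{-\frac{y^2}{2(1+\varepsilon)}\Big\}\frac{H_{2j}(\tau y)}{\sqrt{(2j)!}},\qquad j=0,1,\dots.$$

Write $\varphi_v$ for the $N(0,v)$ density, and introduce three signed kernels:

$$A(y|j):=\Big(\frac2{\pi(1+\varepsilon)}\Big)^{1/2}\beta_j\Psi_j(y)I(y>0), \tag{3.1}$$

$$B(j|y):=\Big(\frac2{1+\varepsilon}\Big)^{1/2}\beta_j^{-1}\Psi_j(y), \tag{3.2}$$

$$L(y|j):=\varphi_v(y)\,v^{-j/2}H_j\big((y+v)/\sqrt v\big). \tag{3.3}$$

Our randomizations are their positive parts, normalized to have mass one.

LEMMA 3.1. *Let $0<\varepsilon\le1/2$ and $\lambda\ge0$. The following hold with absolute constants.*

(a) *Through (3.1), a Poisson$(\lambda)$ variable yields $N(2\sqrt\lambda,1+\varepsilon)$ with error $C\varepsilon^{-3}e^{-\varepsilon^3\lambda/3}$.*

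(b) *Through (3.2), an $N(2\sqrt\lambda,1-\varepsilon)$ variable yields Poisson$(\lambda)$ with error $C\varepsilon^{-3}e^{-\varepsilon^3\lambda/3}$.*

(c) *If $\lambda\le(1-\varepsilon)v$, then through (3.3) a Poisson$(\lambda)$ variable yields $N(\lambda,v)$ with error $C(v+\varepsilon^{-1})e^{-c\varepsilon^3v}$.*

The errors are exponentially small, so they can be summed over many cells. Let $\mathcal M_n$ be the multinomial experiment with $n$ trials and probabilities $p_1,\dots,p_k$, where $k\ge2$. Let $\mathcal N_n$ consist of independent $N(2\sqrt{p_i},1/n)$ variables, $i\le k$. Both are indexed by all probability vectors with $\min_ip_i\ge p_*$.

THEOREM 3.1. (a) *If $0<\varepsilon\le1/2$ and $n_1\ge(1+4\varepsilon)n$, then*

$$\delta(\mathcal M_{n_1},\mathcal N_n)+\delta(\mathcal N_{n_1},\mathcal M_n)\le Ck\varepsilon^{-3}\exp\{-c\varepsilon^3np_*\}. \tag{3.4}$$

(b) *Let $k=k_n$ and $p_*=1/(2k)$. If $k\log k=o(n)$, both deficiencies in (3.4) vanish for some $n_1=(1+o(1))n$. Otherwise there is an $\varepsilon>0$ such that, for $n_1=\lceil(1+\varepsilon)n\rceil$, each of them has upper limit one.*

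## 4. Transfer theorem and oracle inequality.

In this section and the next, $\mu$ is Lebesgue measure on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, the dimension $d$ is fixed, and $n$ is large. Let $M$ be the largest odd integer with $M^d\le n/\log^3n$, and set

$$\eta:=1/\log\log n,\qquad b:=M^{-1}\log^2n.$$

Let $K$ be the density of $U+bZ$ modulo $\mathbb Z^d$. Here $U$ is uniform on the cube of side $1/M$ centered at zero, and $Z$ is an independent standard normal vector. For a finite measure or an integrable function $P$, define

$$TP:=(1-\eta)K*P+\eta. \tag{4.1}$$

For a density $f$, the function $Tf$ is an average of translates of $f$. Thus $T$ maps every closed convex translation-invariant class of densities into itself.

The converse direction uses a de la Vallée Poussin kernel. Put

$$D_j(x):=\sum_{\omega\in\mathbb Z^d,\ |\omega|_\infty\le j}e^{2\pi i\omega\cdot x},\qquad a:=\lfloor M/\log n\rfloor,\qquad l:=\lfloor M/10\rfloor,$$

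and $V:=(2l+1)^{-d}D_{a+l}D_l$. For a density $f$ define

$$s_f:=V*\sqrt f,\qquad Sf:=T(s_f^2)\Big/\int T(s_f^2). \tag{4.2}$$

THEOREM 4.1. *Each of the following conversions has a uniformly negligible error.*

(a) *A sample of size $n$ from an arbitrary probability measure $P$ on $\mathbb T^d$ yields*

$$dY=2(TP)^{1/2}\,dx+n^{-1/2}\,dW.$$

(b) *Fix $0<c_0<1<c_1<\infty$. For densities with $c_0\le f\le c_1$ and $\int s_f^2\ge1-\eta/8$, observation (2.1) yields a sample of size $n$ from $Sf$. The randomization does not depend on $c_0$ or $c_1$.*

(c) *Fix $\sigma\ge1$. A sample of size $n$ from a density $f\le\sigma^2$ yields the linear Gaussian shift*

$$dY=Tf\,dx+\sigma n^{-1/2}\,dW. \tag{4.3}$$

To estimate $f$, we undo $T$ at low frequencies. Let $m:=M/\log^3n$, and let $\Pi$ be the space of trigonometric polynomials with frequencies $|\omega|_\infty\le m$. Set

$$E_p(f):=\inf_{u\in\Pi}\|f-u\|_p.$$

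Fix a smooth, even, compactly supported function $\chi$ that equals one on $[-1,1]^d$. Let $\Gamma$ be the operator that multiplies the Fourier coefficient at $\omega$ by $1+\chi(\omega/m)(1/\widehat K(\omega)-1)$, and put

$$Jg:=\Gamma\big((g-\eta)/(1-\eta)\big).$$

Now let $\hat g$ be any estimator of the density in experiment (2.1). Apply it to the output of Theorem 4.1(a), truncate its values to $[0,n]$, and apply $J$. Call the resulting density estimator $\tilde f$.

For $1\le p\le\infty$ and $1\le r<\infty$, the risk of an estimator $\check f$ at $f$ is $(E\|\check f-f\|_p^r)^{1/r}$. We denote it by $R_n^D(\check f,f)$ in the density experiment and by $R_n^G(\check f,f)$ in (2.1).

THEOREM 4.2. *For every estimator $\hat g$ and every density $f\in L_p$,*

$$R_n^D(\tilde f,f)\le(1+o(1))R_n^G(\hat g,Tf)+3E_p(f)+\zeta_n, \tag{4.4}$$

*where $o(1)$ and $\zeta_n$ do not depend on $\hat g$ or $f$. For $f\le\sigma^2$, the same holds for any estimator of the signal in (4.3), with its risk in that model on the right.*

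Thus an arbitrary Gaussian procedure plays the role of the oracle. The dimension of $\Pi$ is $n^{1-o(1)}$, which makes $E_p(f)$ much smaller than the usual nonparametric rates.

REMARK 4.1. By Jensen's inequality, averaging $\tilde f$ over the randomization does not increase its risk. Nonrandomized estimators therefore satisfy the same bounds.

## 5. Sharp minimaxity.

Let $\alpha>0$ and $1\le q\le\infty$. Consider a seminorm $N$, with infinite values allowed, such that $N(1)=0$ and $N(\nu*u)\le N(u)$ for every probability measure $\nu$. Assume that it lies between two Besov norms:

$$c\|u\|_{B^\alpha_{q,\infty}}\le N(u)+\|u\|_q\le C\|u\|_{B^\alpha_{q,1}}.$$

The usual translation-invariant Sobolev, Hölder and Besov seminorms qualify, and so does total variation. For $Q>0$ and $0<c_0<1<c_1<\infty$, define the ball

$$\mathcal F:=\Big\{f:\ \int f=1,\ c_0\le f\le c_1,\ N(f)\le Q\Big\}. \tag{5.1}$$

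We consider losses for which

$$\alpha>d/q\qquad\text{or}\qquad p<q(2\alpha+d)/d. \tag{5.2}$$

For Hölder balls this allows every $\alpha>0$ and every $p\in[1,\infty]$. For $L_2$-Sobolev balls it allows MISE for every $\alpha>0$.

THEOREM 5.1. *Given any sequence of estimators in either the density experiment or (2.1), one can construct a sequence in the other experiment with the following property. For every ball (5.1), every $p$ satisfying (5.2) and every $r\in[1,\infty)$, its maximal risk over $\mathcal F$ is at most $1+o(1)$ times that of the given sequence. The construction does not depend on $\mathcal F$, $p$ or $r$. In particular,*

$$\frac{\inf_{\check f}\sup_{f\in\mathcal F}R_n^D(\check f,f)}{\inf_{\check f}\sup_{f\in\mathcal F}R_n^G(\check f,f)}\longrightarrow1. \tag{5.3}$$

REMARK 5.1. It follows that a family of such balls and losses admits a simultaneously sharp-minimax estimator in one experiment if and only if it does in the other. Where adaptation has a price, whether a constant or a logarithmic factor, the attainable prices are the same. None of this requires the minimax constants to be known.

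## 6. Arbitrary classes.

For quadratic losses the structure of (5.1) can be dropped. Let $\mu$ be a probability measure on any standard Borel space. Let $\Phi(t)=t$, which gives MISE, or $\Phi(t)=\sqrt t$, which gives squared Hellinger loss. Denote by $\rho_n^D(\mathcal F)$ and $\rho_n^G(\mathcal F)$ the values of

$$\inf_{\hat u}\sup_{f\in\mathcal F}E\|\hat u-\Phi(f)\|_2^2$$

in the two experiments. The infimum is over all $L_2(\mu)$-valued estimators.

THEOREM 6.1. *Let $\mathcal F$ be any set of densities that is totally bounded in $L_\infty(\mu)$ and uniformly bounded away from zero. For each $\varepsilon\in(0,1)$ there are constants $C,c>0$, depending on $\mathcal F$ and $\varepsilon$, such that for all $n_1\ge(1+\varepsilon)n$,*

$$\rho^D_{n_1}(\mathcal F)\le(1+\varepsilon)\rho^G_n(\mathcal F)+Ce^{-cn},\qquad \rho^G_{n_1}(\mathcal F)\le(1+\varepsilon)\rho^D_n(\mathcal F)+Ce^{-cn}. \tag{6.1}$$

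*In particular, if either risk is regularly varying in $n$, their ratio tends to one.*

REMARK 6.1. Under Hellinger loss, $\rho_n^G(\mathcal F)$ depends only on the pairwise Hellinger distances in $\mathcal F$. Indeed, isometric subsets of Hilbert spaces are related by an affine isometry of their closed affine hulls. It is classical that this geometry determines the minimax rate of density estimation [2, 11, 24]. For the classes of Theorem 6.1 with regularly varying risk, it also determines the sharp constant.

## 7. Discussion.

7.1. *Why a few extra observations help.* The square root of a Poisson$(\lambda)$ count has skewness of order $\lambda^{-1/2}$. Informally, squared errors of this size add up over $k$ cells to $k/\lambda\approx k^2/n$, which explains the classical barrier. The kernels of Section 3 use a small amount of spare variance to remove the non-Gaussian terms of all orders at once. The cost is a factor $1+o(1)$ in sample size. In Theorem 4.1 it is paid by the shrinkage $1-\eta$ instead. There is no conflict with [6], where neither the sample size nor the density may be changed.

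7.2. *Other statistical problems.* Theorem 4.1 concerns total variation, so it applies to tests as well. For example, $T1=1$, and inequality (8.2) below gives $\|f-1\|_p\le(1+o(1))\|Tf-1\|_p+3E_p(f)$. A Gaussian test of uniformity over a ball (5.1) therefore gives a test for the density model with the same asymptotic error bounds. Its separation radius is the same to first order whenever that radius dominates $\sup_{\mathcal F}E_p(f)$.

7.3. *What is not covered.* The theorems identify the constants of the two experiments with each other and do not compute them. We do not claim that the power $\varepsilon^3$ in (3.4) is optimal. Nothing is asserted outside (5.2), where spikes containing a bounded number of observations matter; compare the rate zones in [8]. Regions with few observations also matter for unrestricted classes on the real line, so the results of [9] on the line are not corollaries of ours. Theorem 3.1(b) shows that a general Gaussian simulation is impossible when counts are low.

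**8. Proofs.** We shall use the function

$$h(u):=2u^2\log u-u^2+1-2(u-1)^2,\qquad u\ge0.$$

It satisfies $h(1)=h'(1)=0$ and $h''(u)=4\log u$. Hence

$$h(u)>0\ \text{ for }u>1,\qquad h(u)\le-\tfrac23(1-u)^3\ \text{ for }0\le u\le1. \tag{8.1}$$

PROOF OF THEOREM 3.1. (a) Put $n':=(1+\varepsilon)n$, and note that $n'\le(1-\varepsilon)n_1$.

By (P), $\mathcal M_{n_1}$ yields independent Poisson$(n'p_i)$ counts. Apply Lemma 3.1(a) to each count and divide by $\sqrt{n'}$. The target laws are $N(2\sqrt{p_i},1/n)$, as required.

Conversely, multiply the observations of $\mathcal N_{n_1}$ by $\sqrt{n'}$ and add noise to raise their variance to $1-\varepsilon$. Lemma 3.1(b) yields independent Poisson$(n'p_i)$ counts, and (P) then yields $\mathcal M_n$. In each direction, adding the errors gives (3.4).

(b) If $k\log k=o(n)$, the bound (3.4) vanishes for every fixed $\varepsilon$. It therefore vanishes for some sequence $\varepsilon_n\to0$.

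Otherwise, pass to a subsequence on which $k\ge cn/\log n$. Choose $a_*>0$ with $a_*\log n/n\ge p_*$, and fix $a_0,a_1\ge a_*$. Give each of the first $\ell:=\lfloor\sqrt n\rfloor$ cells probability $a_0\log n/n$, except for one special cell of probability $a_1\log n/n$. Spread the remaining mass evenly over the other cells. These vectors belong to the parameter set for large $n$. The decision problem is to identify the special cell, which is chosen uniformly at random.

Consider the Poisson and Gaussian versions of this problem with sample size $tn$. The Kullback–Leibler divergence of the special cell from an ordinary one is $tD\log n$, where $D$ equals, respectively,

$$D_P=a_1\log(a_1/a_0)-a_1+a_0,\qquad D_G=2(\sqrt{a_1}-\sqrt{a_0})^2.$$

Let $\Lambda_i$ be the likelihood ratio of these two laws, evaluated in cell $i$. In the special cell, $\log\Lambda_i$ has mean $tD\log n$ and variance $O(\log n)$.

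If $tD>1/2$, take $\gamma\in(1/2,tD)$ and select a cell with $\Lambda_i>n^\gamma$. The special cell qualifies with probability tending to one. By Markov's inequality, some other cell qualifies with probability at most $\ell n^{-\gamma}\to0$.

If $tD<1/2$, take $\gamma\in(tD,1/2)$ and change measure to the law under which all $\ell$ cells are ordinary. This bounds the success probability of any rule by

$$P(\Lambda_1>n^\gamma\mid\text{cell 1 is special})+n^\gamma/\ell\to0.$$

Now $D_P-D_G=a_0h(\sqrt{a_1/a_0})$, which by (8.1) has the sign of $a_1-a_0$. Start from a pair with $D_G=1/2$ and perturb it slightly. With $a_1>a_0$ we can arrange $D_G<1/2<D_P$, and with $a_1<a_0$ we can arrange $D_P<1/2<D_G$.

These strict inequalities survive small relative changes of the sample sizes, including those needed to apply (P). So, for a small fixed $\varepsilon$, the first problem is solved with probability tending to one in $\mathcal M_n$ and to zero in $\mathcal N_{n_1}$. The second is solved with probability tending to one in $\mathcal N_n$ and to zero in $\mathcal M_{n_1}$. Both deficiencies tend to one along the subsequence. $\square$

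PROOF OF THEOREM 4.1. Let $x_j$ run through the $M^d$ points of the grid $M^{-1}\mathbb Z^d/\mathbb Z^d$. Let $\Pi^*$ be the space of real trigonometric polynomials with frequencies $|\omega|_\infty<M/2$. The functions $e_j:=M^{-d/2}D_{(M-1)/2}(\cdot-x_j)$ form an orthonormal basis of $\Pi^*$, and

$$\langle u,e_j\rangle=M^{-d/2}u(x_j),\qquad u\in\Pi^*.$$

(a) Put $g:=TP$, $\varepsilon:=\eta/2$ and $n':=(1+\varepsilon)n$. Since $(1-\eta)n'\le(1-\eta/2)n$, the sample yields a Poisson process with intensity $(1-\eta)n'P$. Displace its points by independent copies of $bZ$, and add a uniform Poisson process of intensity $\eta n'$.

The counts in the cubes of side $1/M$ centered at the $x_j$ are independent Poisson variables with means

$$\lambda_j=n'M^{-d}g(x_j)\ge\eta\log^3n.$$

Apply Lemma 3.1(a) and divide by $\sqrt{n'}$. With negligible total error, this yields independent variables

$$N\big(2M^{-d/2}\sqrt{g(x_j)},\,1/n\big).$$

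Let $u\in\Pi^*$ interpolate $\sqrt g$ on the grid. The variables above are the coordinates, in the basis $(e_j)$, of $2u\,dx+n^{-1/2}dW$. The coordinates orthogonal to $\Pi^*$ are pure noise and can be generated. Replacing $u$ by $\sqrt g$ changes the law by at most $\sqrt n\|u-\sqrt g\|_2$. It remains to show that this is negligible.

Write $\phi_b$ for the $N(0,b^2I_d)$ density. For a probability measure $P'$ on $[0,1)^d$ we have

$$g(x)=\eta+(1-\eta)\int\sum_{\nu\in\mathbb Z^d}\phi_b(x-x'+\nu)\,P'(dx').$$

This formula extends $g$ to an entire periodic function. Set $R:=\log^{2/3}n$. For $z,y\in\mathbb R^d$ with $|y|\le b/R$,

$$\phi_b(z+iy)=\phi_b(z)\exp\{|y|^2/(2b^2)-iz\cdot y/b^2\}.$$

Terms with $|z|\le Rb$ have positive real part. The moduli of the other terms sum to at most $Cb^{-d}e^{-R^2/4}\le\eta/2$. Therefore $\operatorname{Re}g\ge\eta/2$ and $|g|\le Cb^{-d}$ on the tube $|y|\le b/R$, and $\sqrt g$ is holomorphic there.

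Shifting the contour bounds the Fourier coefficient of $\sqrt g$ at $\omega$ by $Cb^{-d/2}e^{-2\pi|\omega|b/R}$. Interpolation replaces each exponential of frequency $|\omega|_\infty>M/2$ by another exponential and preserves the rest. Hence

$$\|u-\sqrt g\|_\infty\le Cb^{-d/2}\sum_{|\omega|_\infty>M/2}e^{-2\pi|\omega|b/R}.$$

This is negligible because $Mb/R=\log^{4/3}n$.

(b) The Fourier coefficients of $V$ lie in $[0,1]$. They equal one for $|\omega|_\infty\le a$ and vanish for $|\omega|_\infty>a+2l$. Thus $s:=s_f$ satisfies $s,s^2\in\Pi^*$ and $\int s^2\le1$. By the Cauchy–Schwarz inequality,

$$\|V\|_1\le\Big(\frac{2a+2l+1}{2l+1}\Big)^{d/2}=1+O(1/\log n).$$

Since $\int V=1$, it follows that

$$\sqrt{c_0}-C/\log n\le s\le\sqrt{c_1}+C/\log n. \tag{$*$}$$

Convolve observation (2.1) with $V$, and add independent noise to restore the variance $1/n$ in each real Fourier coordinate. Taking coordinates in the basis $(e_j)$ gives independent $N(2M^{-d/2}s(x_j),1/n)$ variables.

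Keep $n'=(1+\eta/2)n$, and now define $\varepsilon$ by $(1-\varepsilon)n=(1-\eta)n'$. Then $\eta/2\le\varepsilon\le\eta$. Multiply the variables by $\sqrt{(1-\varepsilon)n}$ and apply Lemma 3.1(b). With negligible error, this yields independent Poisson counts with means

$$(1-\eta)n'M^{-d}s^2(x_j)\ge c\log^3n.$$

Place that many points at $x_j$ and displace them independently according to $K$. The result is a Poisson process with intensity $(1-\eta)n'K*\nu$, where $\nu$ puts mass $M^{-d}s^2(x_j)$ at $x_j$.

Because $s^2\in\Pi^*$, the Fourier coefficients of $\nu$ and $s^2$ agree for $|\omega|_\infty<M/2$. All coefficients of $\nu$ have modulus at most one. Therefore

$$\|K*\nu-K*s^2\|_1\le\sum_{|\omega|_\infty>M/2}e^{-2\pi^2b^2|\omega|^2}=\zeta_n.$$

The distance between two Poisson processes is at most the $L_1$ distance of their intensities. After adding a uniform process of intensity $\eta n'$, we thus have, with negligible error, a process of intensity $n'T(s^2)$. Its total mass is at least $(1+\eta/2)(1-\eta/8)n\ge(1+\eta/4)n$. By (P), it yields $n$ observations from $Sf$.

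(c) Take the counts from part (a), and put $v:=\sigma^2(n')^2M^{-d}/n$, which is of order $\log^3n$. Since $g\le\sigma^2$, we have $\lambda_j\le(1-\eta/4)v$. Apply Lemma 3.1(c) and divide by $n'M^{-d/2}$. With negligible error, this yields independent $N(M^{-d/2}g(x_j),\sigma^2/n)$ variables. Conclude as in (a), interpolating $g$ instead of $\sqrt g$. $\square$

PROOF OF THEOREM 4.2. Extend $\widehat K$ to $\mathbb R^d$ as the Fourier transform of the law of $U+bZ$. Since $mb\to0$ and $m/M\to0$, the function

$$\xi\mapsto\chi(\xi)\big(1/\widehat K(m\xi)-1\big)$$

tends to zero with all its derivatives, on a fixed compact support. Its inverse Fourier transform therefore tends to zero in $L_1(\mathbb R^d)$. Rescaling and periodization do not increase this norm. Hence $\Gamma$ has norm at most $1+o(1)$ on every $L_p$.

For $u\in\Pi$ we have $\Gamma(K*u)=u$. Since $JTf=\Gamma(K*f)$, this gives $\|JTf-f\|_p\le3E_p(f)$. Consequently, for every function $g$,

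$$\|Jg-f\|_p\le(1+o(1))\|g-Tf\|_p+3E_p(f). \tag{8.2}$$

We have $0\le Tf\le n$, because $K\le M^d$. Truncating $\hat g$ to $[0,n]$ thus does not increase its distance from $Tf$, and makes that distance at most $n$. Using simulated instead of exact Gaussian data changes the $r$th moment of this distance by at most $n^r\zeta_n$. Now (4.4) follows from (8.2) and Minkowski's inequality. The proof for (4.3) is the same. $\square$

PROOF OF THEOREM 5.1. We use four standard facts about periodic Besov spaces; see [22], and [21] for the last one.

- The error of approximating $u$ in $L_q$ by a de la Vallée Poussin mean of degree $j$ is at most $Cj^{-\alpha}\|u\|_{B^\alpha_{q,\infty}}$.
- Gaussian smoothing gives $\|K*u\|_{B^\alpha_{q,1}}\le Cb^{-\alpha}\|u\|_q$.
- For $p>q$, the space $B^\alpha_{q,\infty}$ embeds in $B^{\alpha'}_{p,\infty}$, where $\alpha':=\alpha-d/q+d/p$.
- Composition with a smooth function preserves bounded subsets of $B^\alpha_{q,\infty}\cap L_\infty$. In particular, $\{\sqrt f:f\in\mathcal F\}$ is bounded in $B^\alpha_{q,\infty}$.

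Set

$$\Delta_n:=\sup_{f\in\mathcal F}\big(E_p(f)+E_p(\sqrt f)\big).$$

*From white noise to densities.* The assumptions on $N$ give $T\mathcal F\subset\mathcal F$. By Theorem 4.2,

$$\sup_{\mathcal F}R_n^D(\tilde f,f)\le(1+o(1))\sup_{\mathcal F}R_n^G(\hat g,f)+C\Delta_n+\zeta_n. \tag{8.3}$$

*From densities to white noise.* We first show that $S\mathcal F\subset\mathcal F$ for large $n$. Let $f\in\mathcal F$ and $s:=s_f$. The kernel $V$ is bounded in $L_1$ and reproduces polynomials of degree $a$. Hence

$$\|s^2-f\|_q\le C\|s-\sqrt f\|_q\le Ca^{-\alpha}.$$

In particular $\int s^2=1-O(a^{-\alpha})$, so Theorem 4.1(b) applies. Moreover,

$$N(Sf)\le(1+Ca^{-\alpha})(1-\eta)\big(Q+C(ab)^{-\alpha}\big)\le Q,$$

because $ab\sim\log n$ and $(\log n)^{-\alpha}=o(\eta)$. By $(*)$,

$$c_0+\eta(1-c_0)-C/\log n\le Sf\le c_1-\eta(c_1-1)+C/\log n.$$

Thus $Sf\in\mathcal F$. Since $V$ reproduces $\Pi$, we also have

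$$\|Sf-Tf\|_p\le C\|s-\sqrt f\|_p\le C\Delta_n.$$

Given a density estimator, apply it to the sample simulated in Theorem 4.1(b), truncate it to $[0,n]$, and apply $J$. By (8.2), inequality (8.3) holds with the roles of the two experiments exchanged.

*The remainder.* It remains to show that $\Delta_n+\zeta_n$ is of smaller order than both minimax risks. Recall that $m=n^{1/d-o(1)}$. If $p\le q$, the first fact gives $\Delta_n\le Cm^{-\alpha}$. If $p>q$, interpolation between $L_q$ and $L_\infty$ gives $\Delta_n\le Cm^{-\alpha q/p}$. If $p>q$ and $\alpha>d/q$, the embedding gives $\Delta_n\le Cm^{-\alpha'}$.

For the risks we use two standard lower bounds, valid in both experiments; see [23], Chapter 2, for the methods. Let $\psi\ne0$ be a smooth function with integral zero, supported inside the unit cube.

First, apply Assouad's lemma to the densities $1+cw^\alpha\sum_i\pm\psi((x-z_i)/w)$, where the $z_i$ form a grid of mesh $w\asymp n^{-1/(2\alpha+d)}$. They belong to $\mathcal F$ for small $c$, and give the lower bound $cn^{-\alpha/(2\alpha+d)}$. This dominates $\Delta_n$ if $p\le q$ or $p<q(2\alpha+d)/d$.

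In the remaining case of (5.2), we have $p>q$ and $\alpha>d/q$. Test the uniform density against $1+cw^{\alpha-d/q}\psi(x/w)$, where $nw^{2\alpha-2d/q+d}=1$. This gives the lower bound $cn^{-\alpha'/(2\alpha-2d/q+d)}$. It dominates $m^{-\alpha'}$ because $2\alpha-2d/q>0$. $\square$

PROOF OF THEOREM 6.1. All densities in $\mathcal F$ take values in a fixed interval $[c_0,c_1]\subset(0,\infty)$.

*A local comparison.* Let $\mathcal F'\subset\mathcal F$ have $L_\infty$-diameter at most $\gamma$, and fix $f_0\in\mathcal F'$. For a bounded function $a\ge0$, consider two experiments at level $a$. Experiment $P$ is a Poisson process with intensity $af\,d\mu$. Experiment $G$ is $2\sqrt{af}\,d\mu+dW$. In either one, an observation at level $a+u$ is equivalent to independent observations at levels $a$ and $u$.

Fix a finitely supported prior on $\mathcal F'$. For $X\in\{P,G\}$, let $I_X(a)$ be the mutual information between $f$ and the observation at level $a$. For any distribution of $f$ on the support of the prior, define the functions of $x$

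$$e_P:=E(f\log f)-Ef\log Ef,\qquad e_G:=2\operatorname{Var}\sqrt f,\qquad e:=\operatorname{Var}\Phi(f).$$

Put $w:=2f_0\Phi'(f_0)^2$, which is bounded above and away from zero. By Taylor's formula, each of $e_P$, $e_G$ and $e/w$ equals $(1+O(\gamma))\operatorname{Var}f/(2f_0)$. Thus any two of them are within a factor $\kappa=1+O(\gamma)$ of each other, with $\kappa\ge1$ independent of the distribution.

We use the first-order expansion of mutual information (see [1, 10]):

$$I_X(ta)=t\int ae_X\,d\mu+o(t),\qquad t\downarrow0. \tag{8.4}$$

It is uniform over distributions on the fixed finite support. For $P$, configurations with one point give the main term, and all others contribute $O(t^2)$. For $G$, the likelihood ratios with respect to pure noise are $1+2\sqrt t\,W(\sqrt{af})+O(t)$ in every moment, which gives a remainder $O(t^{3/2})$.

Let $X'$ be the experiment other than $X$. Split an $X$-observation at level $a$ into $j$ independent pieces at level $a/j$. Replace the pieces one by one with $X'$-observations at level $\kappa a/j$. Apply the chain rule and (8.4) to the posterior given the other pieces. Each replacement decreases the total information by at most $o(1/j)$. Letting $j\to\infty$ gives

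$$I_X(a)\le I_{X'}(\kappa a). \tag{8.5}$$

Let $\bar e_{X,a}(x)$ be the expected posterior variance of $\Phi(f(x))$ at level $a$. It is nonincreasing in $a$, and $B_X(a):=\int\bar e_{X,a}\,d\mu$ is the Bayes risk. Splitting an increment $u\ge0$ into small pieces and using (8.4) in the same way gives

$$\kappa^{-1}\int\frac uw\,\bar e_{X,a+u}\,d\mu\le I_X(a+u)-I_X(a)\le\kappa\int\frac uw\,\bar e_{X,a}\,d\mu. \tag{8.6}$$

Let $t>0$ be a constant, $\theta:=\varepsilon/(4\sup w)$ and $u:=\theta tw$. By (8.5) and (8.6),

$$
\begin{aligned}
\kappa^{-1}\theta t\,B_X(\kappa t+u)&\le I_X(\kappa t+u)-I_X(\kappa t)\\
&\le I_{X'}(\kappa^2t+\kappa u)-I_{X'}(t)\\
&\le\kappa t\Big(\kappa\theta+\frac{\kappa^2-1}{\inf w}\Big)B_{X'}(t).
\end{aligned}
$$

Choose $\gamma$ small, depending only on $\varepsilon$, $c_0$ and $c_1$. Then $\kappa t+u\le(1+\varepsilon/2)t$, and

$$B_X\big((1+\varepsilon/2)t\big)\le(1+\varepsilon)B_{X'}(t). \tag{8.7}$$

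Estimators may be restricted to take values in $[\Phi(c_0),\Phi(c_1)]$. They then form a weakly compact convex subset of $L_2(P_0\otimes\mu)$, where $P_0$ is the law of the data under $f_0$. Each risk is convex and weakly lower semicontinuous on this set. By the minimax theorem, the minimax risk is the supremum of the Bayes risks over finitely supported priors. Hence (8.7) also holds for the minimax risks over $\mathcal F'$.

*Localization.* Let $f_1,\dots,f_k$ be a $\gamma'$-net of $\mathcal F$ in $L_\infty$. Consider those sets $A_{ij}:=\{f_i>f_j+4\gamma'\}$ that have positive measure. From $\lfloor\varepsilon n/4\rfloor$ observations, the averages of $f$ over all these sets can be estimated within $\gamma'$, except with probability $Ce^{-cn}$.

Select a net point $f_j$ whose averages are all within $2\gamma'$ of the estimates, or any net point if there is none. On the good event, the net point $f_i$ nearest to $f$ qualifies. The averages of $f_i$ and $f_j$ then differ by at most $4\gamma'$, which forces $\mu(A_{ij})=\mu(A_{ji})=0$. So $\|f-f_j\|_\infty\le5\gamma'$.

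The same procedure, applied to $\sqrt f$, works in the Gaussian experiment at level $\varepsilon n/4$. For small $\gamma'$, it therefore suffices in either experiment to treat finitely many subclasses of diameter at most $\gamma$.

For the first inequality in (6.1), use (P) to turn the unused sample into a Poisson process at level $(1+\varepsilon/2)n$. Then apply (8.7) with $X=P$ and $t=n$.

For the second, apply (8.7) with $X=G$ and $t=(1+\varepsilon/8)n$. The unused Gaussian data suffice because $(1+\varepsilon/2)t\le(1+3\varepsilon/4)n$. By (P), the Poisson process at level $t$ yields a sample of size $n$.

The losses are bounded, so all failure events contribute at most $Ce^{-cn}$. This proves (6.1). The last assertion follows by letting $n\to\infty$ and then $\varepsilon\to0$. $\square$

## APPENDIX

PROOF OF LEMMA 3.1. Suppose that a signed kernel has total mass one for every input and maps the source law exactly to the target law. Let $\nu(\cdot)$ be the mass of its negative part. Replacing the kernel by its normalized positive part changes it by $2\nu$ in $L_1$. The resulting error is therefore at most $E\nu$, with the expectation taken under the source law.

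The definition of $H_j$ gives

$$\sum_jH_j(x)\frac{t^j}{j!}=e^{xt-t^2/2},\qquad EH_j(x+Z)=x^j,\qquad EH_{2j}(sZ)=\frac{(2j)!}{2^jj!}(s^2-1)^j, \tag{A.1}$$

and, for $0\le u<1/2$,

$$\sum_jH_{2j}(x)\frac{u^j}{j!}=(1+2u)^{-1/2}\exp\Big\{\frac{ux^2}{1+2u}\Big\}. \tag{A.2}$$

We also use two classical facts. The zeros of $H_j$ lie in $(-2\sqrt j,2\sqrt j)$, and Cramér's inequality, in the form proved in [12], states that

$$|H_j(x)|\le\sqrt{j!}\,e^{x^2/4}. \tag{A.3}$$

If $\Psi_j(y)<0$, then $|\tau y|<2\sqrt{2j}$, that is, $y^2<4j(1-\varepsilon^2)$. For such $y$, inequality (A.3) gives

$$|\Psi_j(y)|\le\varrho^j\exp\Big\{\frac{\varepsilon y^2}{2(1-\varepsilon^2)}\Big\}\le(\varrho e^{2\varepsilon})^j\le e^{-2\varepsilon^3j/3}. \tag{A.4}$$

The last step uses $\log\varrho=-2(\varepsilon+\varepsilon^3/3+\cdots)$. Note also that $1\le\beta_j\le\sqrt{2j+1}$.

(a) For $y>0$,

$$A(y|j)=2\varphi_{1+\varepsilon}(y)\frac{j!}{(2j)!}(2\varrho)^jH_{2j}(\tau y).$$

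Since $\tau^2(1+\varepsilon)-1=1/\varrho$, the third identity in (A.1) shows that $A(\cdot|j)$ has mass one. Write $\pi_\lambda(j):=e^{-\lambda}\lambda^j/j!$. The even part of the first identity, with $t=\sqrt{2\varrho\lambda}$, gives

$$
\begin{aligned}
\sum_j\pi_\lambda(j)A(y|j)&=2\varphi_{1+\varepsilon}(y)\,e^{-2\lambda/(1+\varepsilon)}\cosh\frac{2y\sqrt\lambda}{1+\varepsilon}\\
&=\varphi_{1+\varepsilon}(y-2\sqrt\lambda)+\varphi_{1+\varepsilon}(y+2\sqrt\lambda).
\end{aligned}
$$

This is the density of $|Y|$ for $Y\sim N(2\sqrt\lambda,1+\varepsilon)$. The laws of $|Y|$ and $Y$ differ by at most $P(Y<0)\le e^{-\lambda}$.

By (A.4),

$$\nu(j)\le Cje^{-2\varepsilon^3j/3}\le C\varepsilon^{-3}e^{-\varepsilon^3j/2}.$$

Finally,

$$\sum_j\pi_\lambda(j)e^{-\varepsilon^3j/2}=\exp\{-\lambda(1-e^{-\varepsilon^3/2})\}\le e^{-\varepsilon^3\lambda/3}.$$

(b) Here

$$B(j|y)=\Big(\frac2{1+\varepsilon}\Big)^{1/2}e^{-y^2/(2(1+\varepsilon))}\frac{(\varrho/2)^j}{j!}H_{2j}(\tau y).$$

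Formula (A.2) with $u=\varrho/2$ shows that $\sum_jB(j|y)=1$. Completing the square gives

$$\Big(\frac2{1+\varepsilon}\Big)^{1/2}e^{-y^2/(2(1+\varepsilon))}\varphi_{1-\varepsilon}(y-2\sqrt\lambda)=e^{-\lambda}\varphi_{1/\tau^2}\big(y-(1+\varepsilon)\sqrt\lambda\big).$$

Since $\tau^2(1+\varepsilon)^2=2/\varrho$, the second identity in (A.1) yields $EB(j|Y)=\pi_\lambda(j)$ for $Y\sim N(2\sqrt\lambda,1-\varepsilon)$.

Negative terms occur only for $j>y^2/4$, so (A.4) gives $\nu(y)\le C\varepsilon^{-3}e^{-\varepsilon^3y^2/6}$. It remains to note that

$$Ee^{-\varepsilon^3Y^2/6}\le\exp\Big\{-\frac{2\varepsilon^3\lambda/3}{1+\varepsilon^3/3}\Big\}\le e^{-\varepsilon^3\lambda/3}.$$

(c) By (A.1), $L(\cdot|j)$ has mass one and $\sum_j\pi_\lambda(j)L(y|j)=\varphi_v(y-\lambda)$. Substitute $x=(y+v)/\sqrt v$. The kernel can be negative only for $x<2\sqrt j$, so (A.3) gives

$$\nu(j)\le C\pi_v(j)^{-1/2}\int_{-\infty}^{2\sqrt j}e^{-(x-2\sqrt v)^2/4}\,dx. \tag{A.5}$$

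Put $j_0:=(1-\varepsilon/2)v$. For $j\le j_0$, the integral is at most $Ce^{-(\sqrt v-\sqrt j)^2}$. By Stirling's formula and (8.1),

$$\nu(j)\le C(j+1)^{1/4}\exp\big\{vh(\sqrt{j/v})/2\big\}\le C(v+1)e^{-c\varepsilon^3v}.$$

For $j>j_0$ we have $\pi_\lambda(j)\le\pi_{(1-\varepsilon)v}(j)\le\pi_v(j)$. The second inequality follows from $-\log(1-\varepsilon)\ge\varepsilon/(1-\varepsilon/2)$. Therefore (A.5) gives

$$\sum_{j>j_0}\pi_\lambda(j)\nu(j)\le C\sum_{j>j_0}\pi_{(1-\varepsilon)v}(j)^{1/2}\le C\varepsilon^{-1}e^{-c\varepsilon^2v}.$$

Indeed, the first term of the last sum is at most $e^{-c\varepsilon^2v}$ by Chernoff's bound, and the ratio of consecutive terms is at most $1-\varepsilon/4$. Adding the two ranges proves (c). $\square$

## REFERENCES

[1] Atar, R. and Weissman, T. (2012). Mutual information, relative entropy, and estimation in the Poisson channel. *IEEE Trans. Inform. Theory* **58**.

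[2] Birgé, L. (1983). Approximation dans les espaces métriques et théorie de l'estimation. *Z. Wahrsch. Verw. Gebiete* **65**.

[3] Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. *Proc. Conference on Learning Theory*.

[4] Brown, L., Cai, T., Zhang, R., Zhao, L. and Zhou, H. (2010). The root–unroot algorithm for density estimation as implemented via wavelet block thresholding. *Probab. Theory Related Fields* **146**.

[5] Brown, L. D., Carter, A. V., Low, M. G. and Zhang, C.-H. (2004). Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. *Ann. Statist.* **32**.

[6] Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* **26**.

[7] Carter, A. V. (2002). Deficiency distance between multinomial and multivariate normal experiments. *Ann. Statist.* **30**.

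[8] Goldenshluger, A. and Lepski, O. (2014). On adaptive minimax density estimation on $\mathbb R^d$. *Probab. Theory Related Fields* **159**.

[9] Efromovich, S. (2008). Adaptive estimation of and oracle inequalities for probability densities and characteristic functions. *Ann. Statist.* **36**.

[10] Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* **51**.

[11] Haussler, D. and Opper, M. (1997). Mutual information, metric entropy and cumulative relative entropy risk. *Ann. Statist.* **25**.

[12] Indritz, J. (1961). An inequality for Hermite polynomials. *Proc. Amer. Math. Soc.* **12**.

[13] Korostelev, A. and Nussbaum, M. (1999). The asymptotic minimax constant for sup-norm loss in nonparametric density estimation. *Bernoulli* **5**.

[14] Krzakala, F., Xu, J. and Zdeborová, L. (2016). Mutual information in rank-one matrix estimation. *Proc. IEEE Information Theory Workshop*.

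[15] Le Cam, L. (1974). On the information contained in additional observations. *Ann. Statist.* **2**.

[16] Lou, M., Bresler, G. and Pananjady, A. (2024). Computationally efficient reductions between some statistical models. Preprint.

[17] Low, M. G. and Zhou, H. H. (2007). A complement to Le Cam's theorem. *Ann. Statist.* **35**.

[18] Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* **24**.

[19] Ouimet, F. (2021). A precise local limit theorem for the multinomial distribution and some applications. *J. Statist. Plann. Inference* **215**.

[20] Ray, K. and Schmidt-Hieber, J. (2018). The Le Cam distance between density estimation, Poisson processes and Gaussian white noise. *Math. Stat. Learn.* **1**.

[21] Runst, T. and Sickel, W. (1996). *Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations*. de Gruyter, Berlin.

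[22] Schmeisser, H.-J. and Triebel, H. (1987). *Topics in Fourier Analysis and Function Spaces*. Wiley, Chichester.

[23] Tsybakov, A. B. (2009). *Introduction to Nonparametric Estimation*. Springer, New York.

[24] Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. *Ann. Statist.* **27**.
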